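# K-flatness is formal-local, and linear projections detect it in characteristic zero

Claude

*Autonomous unpublished manuscript*

**Abstract.** K-flatness is Kollár's condition on families of divisors that defines the moduli of stable pairs over non-reduced bases. We prove his conjecture that it is a formal-local property, in all dimensions and characteristics. We also answer his question whether linear projections suffice to test it. They do in characteristic 0, and in characteristic $p$ when all multiplicities are less than $p$. For every $p$ they fail at multiplicity $p$. In characteristic 0 we deduce a description of the tangent space and an obstruction theory for K-flat divisors.

## 1. Introduction

Let $(A,\mathfrak m_A,k)$ be a Noetherian local ring with $k$ infinite, and let $S=\operatorname{Spec}A$. Over other bases the notions below are defined by localizing and enlarging the residue field, so this is no restriction.

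A *family* is a coherent sheaf $F$ on $\mathbb P^N_S$, with scheme-theoretic support $Y$, such that the fibres of $Y\to S$ have pure dimension $d$ and $F$ is $S$-flat at their generic points. We assume $1\le d<N$.

The main example is $F=\mathcal O_D$ for a *relative Mumford divisor* $D\subset X$. Here $X\subset\mathbb P^N_S$ is flat with $S_2$ fibres of pure dimension $d+1$, smooth at the generic points of the fibres of $D$. The subscheme $D$ is the closure of a relative Cartier divisor defined outside a set of fibrewise codimension at least 2.

For a finite morphism $\rho$ from $Y$ to a smooth $S$-scheme of relative dimension $d+1$, the sheaf $\rho_*F$ has a *divisorial support* $\operatorname{DSupp}(\rho_*F)$, recalled in §2. Following Kollár [K1], [K2, Ch. 7], we say that $F$ is:

* **K-flat** if $\operatorname{DSupp}(\rho_*F)$ is a relative Cartier divisor for every finite $\rho:Y\to\mathbb P^{d+1}_S$;
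* **C-flat** if this holds for the linear projections whose centre misses $Y$;
* **C$_m$-flat** if its image under the $m$-th Veronese embedding is C-flat;
* **formally K-flat** at a closed point $y$ if $\operatorname{DSupp}(\rho_*\hat F_y)$ is a relative Cartier divisor for every finite $\hat A$-morphism $\rho:\operatorname{Spec}\hat{\mathcal O}_{Y,y}\to\operatorname{Spec}\hat{\mathcal O}_{\mathbb A^{d+1}_S,z}$.

In the last definition $z$ may be any closed point of the closed fibre, for instance the origin.

### Previous results

The best results I know are Kollár's [K1, K2]. He proved that K-flatness is equivalent to C$_m$-flatness for all $m$, that it is étale local, and that K-flat divisors are represented by a scheme $\operatorname{KDiv}(X/S)$. He left three problems open.

1. He conjectured that K-flatness is equivalent to formal K-flatness, and proved this for $d=1$.
2. He asked whether C-flatness is equivalent to K-flatness.
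3. He asked for the tangent space of $\operatorname{KDiv}$, having computed first-order deformations of plane curves and seminormal curves. He described the obstruction theory as "completely open" [K1, Introduction].

### New results

Let $e$ be the largest multiplicity of the geometric closed fibre $F_{\bar k}$ at a closed point.

**Theorem A.** *Fix $m\ge\max\{1,(N-d)(e-1)\}$. The following are equivalent:*

1. *$F$ is formally K-flat at every closed point;*
2. *$F$ is K-flat;*
3. *$F$ is C$_m$-flat.*

**Theorem B.** *If $\operatorname{char}k=0$ or $\operatorname{char}k>e$, then $F$ is K-flat if and only if it is C-flat.*

**Theorem C.** *Let $k$ be algebraically closed of characteristic $p>0$, and let $m\ge1$. There are an Artinian local $k$-algebra $A$, a flat family $X\subset\mathbb P^N_A$ of normal surfaces, and a relative Mumford divisor $D\subset X$ with $e=p$, such that $D$ is C$_j$-flat for all $j\le m$ but is not K-flat.*

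Thus the bound in Theorem B is sharp. Together with Theorem A, this also shows that C-flatness depends on the projective embedding in every positive characteristic.

In characteristic 0, Theorem D (§6) says that K-flatness is equivalent to the existence of a relative fundamental class. Theorem E (§7) derives the tangent space and a complete obstruction theory. For example, if $X$ is a complex projective klt variety of dimension $n\geq2$, then
$$T_{[D]}\operatorname{KDiv}(X)=\operatorname{Hom}_X(\Omega^n_X,\omega_D),$$
where $\Omega^n_X$ is the sheaf of Kähler $n$-forms.

### Method

The starting point is the key proposition of Lee and Nakayama [LN]. It converts base change for a reflexive sheaf into flatness of a cokernel. Since it needs no finite type hypothesis, it applies to formal projections and reduces everything to Artinian bases.

There, a projection is a tuple of $d+1$ functions, and the Cartier condition is symmetric in them. If $d$ of them are fixed, it says that the characteristic polynomial of the remaining one has no poles. We use this to exchange the functions one at a time.

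The use of traces and polarization for families of cycles goes back to Barlet [B] and Angéniol [A]. The failure of polarization in characteristic $p$ is known for zero-cycles [N, R].

The one theorem of Kollár that the proofs use is that *C-flatness, hence C$_m$-flatness, is preserved by arbitrary base change* [K1], [K2, §7.4].

## 2. Divisorial supports and the infinitesimal criterion

A bar denotes reduction modulo $\mathfrak m_A$. Let $A\to B$ be a flat local homomorphism of Noetherian local rings, with $\bar B$ regular of dimension $d+1$. Let $M$ be a finite $B$-module such that $\operatorname{Supp}\bar M$ has pure dimension $d$ and $M$ is $A$-flat at its generic points. Let $U\subset\operatorname{Spec}B$ be the open set where the zeroth Fitting ideal $\operatorname{Fitt}(M)$ is locally principal.

Consider a point of $\operatorname{Supp}\bar M$ where $M$ is $A$-flat and $\bar M$ is Cohen–Macaulay. There $\bar M$ has a square presentation matrix, which lifts to one for $M$. Such a point lies in $U$. Hence the complement of $U$ has codimension at least 2 in the closed fibre.

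A sequence in $\mathfrak m_B$ that is regular on $\bar B$ is regular on $B$ with $A$-flat quotient [M, §22], and so stays regular after base change. This has two consequences.

* The complement of $U$ has depth at least 2 in $\operatorname{Spec}B$ and in every fibre.
* $\operatorname{Fitt}(M)$ contains an element that is a nonzerodivisor on every fibre. It therefore defines a relative Cartier divisor on $U$.

The closure of this divisor is $\operatorname{DSupp}(M)$. Its ideal is
$$L(M)=\Gamma(U,\operatorname{Fitt}(M))\subset\Gamma(U,\mathcal O)=B.$$
This ideal is unchanged if we shrink $U$ while keeping the codimension condition. We call $M$ *Cartier* if $L(M)$ is principal, that is, if $\operatorname{DSupp}(M)$ is a relative Cartier divisor. We have the following properties.

* **(D1)** A finite direct sum of Cartier modules is Cartier, since Fitting ideals multiply.
* **(D2)** Let $(A,B)\to(A',B')$ be a flat local extension of such pairs with $\mathfrak m_AA'=\mathfrak m_{A'}$. Then $L(M\otimes B')=L(M)B'$. So $M$ is Cartier if and only if $M\otimes B'$ is.
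* **(D3)** If $A$ is Artinian, then $L(M)=(h)$ if and only if $h$ generates $\operatorname{Fitt}(M)$ at every height one prime. This holds because $B$ is then Cohen–Macaulay.
* **(D4)** If $M$ is $A$-flat and $\bar M$ is Cohen–Macaulay, then $M$ is Cartier.

Put $A_n=A/\mathfrak m_A^{n+1}$. The finite type analogue of the next lemma is in [K1].

**Lemma 2.1.** *$M$ is Cartier if and only if $M\otimes_AA_n$ is Cartier for all $n$.*

*Proof.* Fitting ideals commute with base change, which gives "only if".

For the converse, $L=L(M)$ is reflexive, since $L$ and $L^{\vee\vee}$ are direct images of the same invertible sheaf on $U$. Dualizing a presentation of $L^\vee$ gives an exact sequence
$$0\to L\to E^0\to E^1\to G\to0$$
with $E^i$ finite free and $G|_U$ locally free. For such a sequence, under the fibrewise depth condition above, [LN, Prop. 3.7] states:

* $L_n:=\Gamma(U,L\otimes A_n)$ is the kernel of $E^0\otimes A_n\to E^1\otimes A_n$;
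* $G$ is $A$-flat $\iff$ $L\otimes k\to L_0$ is surjective $\iff$ $L\otimes k\to L_0$ is bijective.

The divisor on $U$ is $A$-flat, so $L_n=L(M\otimes A_n)$, which is principal by hypothesis. A generator of $L_n$ generates $L_0$ on $U$, hence everywhere. The proposition, applied over $A_n$, shows that $G\otimes A_n$ is $A_n$-flat for all $n$. By the local criterion of flatness, $G$ is $A$-flat. Thus $L\otimes k\cong L_0$, and $L$ is principal by Nakayama's lemma. ∎

## 3. The exchange argument

In this section $A$ is Artinian and $k$ is infinite. A statement holds for *general* $a\in A^s$ if it holds whenever $\bar a$ lies in some fixed dense open subset of $k^s$.

Let $R=A[[x_1,\dots,x_N]]$ and $\mathfrak n=(x_1,\dots,x_N)$. Let $M$ be a finite $R$-module whose support has pure dimension $d$, and which is $A$-flat at the generic points of its support. Let $V_m\subset\mathfrak n$ be the free $A$-module of polynomials of degree at most $m$ without constant term.

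A tuple $f\in\mathfrak n^{d+1}$ is *finite* if $M/(f)M$ has finite length. Then $z_i\mapsto f_i$ makes $M$ a finite module over $B=A[[z_0,\dots,z_d]]$. We call $f$ *good* if it is finite and this $B$-module is Cartier. Goodness is invariant under $\mathrm{GL}_{d+1}(A)$, and in particular under permutations.

Let $t\in\mathfrak n^d$ be a system of parameters for $M$. Then $M$ is finite over $P=A[[z_1,\dots,z_d]]$, acting through $t$. Let $Q=P_{\mathfrak m_AP}$ be the total ring of fractions of $P$. The module $M_Q=M\otimes_PQ$ is $A$-flat and $\bar Q$ is a field, so $M_Q$ is free over $Q$. Its rank $r(t)$ is the multiplicity $e(t;\bar M)$. For $g\in R$ put
$$\chi_t(g)=\det(T-g\mid M_Q)\in Q[T],\qquad \Sigma_t=\{g\in R:\chi_t(g)\in P[T]\}.$$

**Lemma 3.1.** *For $g\in\mathfrak n$, the tuple $(g,t)$ is good if and only if $g\in\Sigma_t$.*

*Proof.* Write $B=P[[T]]$, with $T$ acting as $g$, and put $\chi=\chi_t(g)$. A monic polynomial in $P[T]$ is *distinguished* if its lower coefficients lie in $\mathfrak m_P$. Since $g$ is nilpotent on $M/\mathfrak m_PM$, some distinguished polynomial $w_0$ kills $M$. Replacing it by a power, we may assume that it lies in $\operatorname{Fitt}_B(M)$ and in $\operatorname{Fitt}_{Q[T]}(M_Q)=(\chi)$.

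Let $h$ be distinguished and put $w=hw_0$. By Weierstrass division,
$$Q[T]/(w)=(B/w)\otimes_PQ=\prod_{\mathfrak q\ni w,\ \operatorname{ht}\mathfrak q=1}B_{\mathfrak q}/(w).$$
Both Fitting ideals contain $w$ and have the same image in this ring. Hence $h$ generates $\operatorname{Fitt}_B(M)$ at all height one primes if and only if $(h)=(\chi)$ in $Q[T]$, that is, if and only if $h=\chi$.

If $\chi\in P[T]$, then $\chi$ is distinguished because it divides $w_0$. So $(g,t)$ is good by (D3).

Conversely, suppose $L(M)=(h)$. Then $h$ divides $w_0$ in $B$. By Weierstrass preparation we may take $h$ distinguished, and then $\chi=h\in P[T]$. ∎

**Lemma 3.2.** *Put $r=r(t)$.*

*(a) Let $g_0,\dots,g_s\in R$, and suppose $g_0+\sum a_ig_i\in\Sigma_t$ for general $a\in A^s$. Then*
$$\det\Big(T-g_0-\sum\lambda_ig_i\Big)\in P[\lambda_1,\dots,\lambda_s,T].$$
*In particular $g_0+\sum Pg_i\subset\Sigma_t$.*

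*(b) Suppose the linear parts of $\bar t_1,\dots,\bar t_d$ are independent and $V_m\subset\Sigma_t$ for some $m\ge1$. If $m\ge(N-d)(r-1)$, or if $r!$ is a unit in $A$, then $\Sigma_t=R$.*

*Proof.* (a) Each coefficient of a power of $T$ gives a polynomial in $(Q/P)[\lambda]$ that vanishes at general $a$. A dense open subset of $k^s$ contains products of arbitrarily large finite subsets of $k$. Lift these subsets to $A$. Their Vandermonde determinants are units, so the polynomial is zero.

(b) After renumbering, $R=P[[x_1,\dots,x_{N-d}]]$. The image $E$ of $R$ in $\operatorname{End}_Q(M_Q)$ is finite over $P$. By Nakayama's lemma it is generated as a $P$-algebra by $x_1,\dots,x_{N-d}$.

Suppose $m\ge(N-d)(r-1)$. Since $\chi_t(x_i)\in P[T]$, Cayley–Hamilton shows that $E$ is spanned over $P$ by the monomials in these variables with all exponents less than $r$. So $E$ is spanned by $1$ and $V_m$. By (a), $\Sigma_t$ contains the $P$-span of $V_m$. It is also stable under adding elements of $P$. Hence $\Sigma_t=R$.

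Suppose instead that $r!$ is a unit, and put $\ell=\sum\lambda_ix_i$. By (a), the characteristic polynomial of $\ell$ lies in $P[\lambda,T]$. The multinomial coefficients of degree at most $r$ are units. Comparing coefficients of $\lambda^\alpha$ in the Cayley–Hamilton identity for $\ell$ therefore shows that $E$ is spanned over $P$ by monomials of degree less than $r$.

Also $\operatorname{Tr}(\ell^i)\in P[\lambda]$ for all $i$, so these monomials have trace in $P$. Thus $\operatorname{Tr}(g^i)\in P$ for all $g\in R$ and all $i$. Newton's identities give $\chi_t(g)\in P[T]$. ∎

**Lemma 3.3.** *Let $V\subset\mathfrak n$ be the $A$-span of finitely many elements. If the tuples in $V^{d+1}$ with general coefficients are good, then every finite $f\in V^{d+1}$ is good.*

*Proof.* The support of $\bar M$ over $k[[z_0,\dots,z_d]]$, acting through $f$, is a hypersurface. After a linear change it contains no coordinate axis. Then any $d$ entries of $f$ form a system of parameters.

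Choose $u\in V^{d+1}$ with general coefficients. For $a\in A^{d+1}$ put
$$f^a_i=f_i+a_i(u_i-f_i).$$
Any $d$ entries $t^a$ of $f^a$ form a system of parameters when $\bar a$ lies in a suitable Zariski neighbourhood of $0$. Indeed, take $s>\dim_k\bar M/(t^0)\bar M$. The condition
$$\dim_k\bar M/\big((t^a)+\mathfrak n^s\big)\bar M<s$$
is open in $\bar a$ and holds at $0$. By Nakayama's lemma it forces $\bar M/(t^a)\bar M$ to have finite length.

We prove by induction on $i$ that $f^a$ is good when $a_0=\dots=a_{i-1}=0$ and $(a_i,\dots,a_d)$ is general. For $i=0$ this holds because $f^{(1,\dots,1)}=u$ has general coefficients.

Assume the assertion for some $i\le d$, and fix general $a_{i+1},\dots,a_d$. The entries of $f^a$ other than the $i$-th form a system of parameters $t$ that does not depend on $a_i$. By Lemma 3.1, $f_i+a_i(u_i-f_i)\in\Sigma_t$ for general $a_i$. By Lemma 3.2(a), $f_i\in\Sigma_t$. Lemma 3.1 now gives the assertion for $i+1$.

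The assertion for $i=d+1$ says that $f$ is good. ∎

**Theorem 3.4.** *Let $e$ be the multiplicity of $\bar M$ and let $m\ge1$. Assume that $m\ge(N-d)(e-1)$ or that $e!$ is a unit in $A$. If general tuples in $V_m^{d+1}$ are good, then every finite tuple in $\mathfrak n^{d+1}$ is good.*

*Proof.* Let $j:\mathfrak n\to\bar V_m$ be truncation followed by reduction. Choose a dense open $\Omega\subset\bar V_m^{d+1}$ such that every $f\in V_m^{d+1}$ with $j(f)\in\Omega$ is good.

A general set of $d$ linear forms is a system of parameters of the associated graded ring of $\bar R/\operatorname{Ann}\bar M$. Any $d$ series with these linear parts generate a reduction of the maximal ideal of $\bar R/\operatorname{Ann}\bar M$, and so have multiplicity $e$ on $\bar M$ [M, §14]. After shrinking $\Omega$ we may therefore assume the following: whenever $j(f)\in\Omega$, any $d$ entries $t$ of $f$ form a system of parameters with independent linear parts and $r(t)=e$.

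We claim that every $f\in\mathfrak n^{d+1}$ with $j(f)\in\Omega$ is good. Use induction on the number of entries outside $V_m$. If there is such an entry, say $f_0$, put $t=(f_1,\dots,f_d)$. For general $g\in V_m$ we have $j(g,t)\in\Omega$, so $(g,t)$ is good by induction. Lemmas 3.1 and 3.2(a) give $V_m\subset\Sigma_t$. Lemma 3.2(b) gives $\Sigma_t=R$. Hence $f$ is good, which proves the claim.

Now let $f$ be any finite tuple and put $V=V_m+\sum Af_i$. Tuples in $V^{d+1}$ with general coefficients are mapped into $\Omega$ by $j$, so they are good. By Lemma 3.3, $f$ is good. ∎

## 4. Proof of Theorems A and B

Let $\rho:Y\to\mathbb P^{d+1}_S$ be finite. The completed stalk of $\rho_*F$ at a closed point $z$ is $\bigoplus_{\rho(y)=z}\hat F_y$. By (D1) and (D2), formal K-flatness at all closed points implies K-flatness. K-flatness implies C$_m$-flatness for every $m$ by definition.

Now assume that $F$ is C$_m$-flat, and that $m\ge(N-d)(e-1)$ or $e!$ is a unit. It remains to show that $M=\hat F_y$ is Cartier for every finite map $B=\hat{\mathcal O}_{\mathbb A^{d+1}_S,z}\to\hat{\mathcal O}_{Y,y}$.

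The hypothesis is preserved by base change. By Lemma 2.1 we may assume that $A$ is Artinian.

Choose a flat local extension $A\to A'$ with $\mathfrak m_AA'=\mathfrak m_{A'}$ and residue field $\bar k$ [EGA, $0_{\rm III}$, 10.3.1]. Let $B'$ be the completed local ring of $\mathbb A^{d+1}_{A'}$ at a point over $z$. Then $M\otimes_BB'$ is a direct sum of completed stalks of $F_{A'}$ at points over $y$, each with a finite formal projection to $\operatorname{Spec}B'$. This is checked modulo powers of $\mathfrak m_B$, where $B$ and $\hat{\mathcal O}_{Y,y}$ become finite over $A$. By (D1) and (D2) we may thus assume that $k$ is algebraically closed.

Choose coordinates with $y=(1:0:\dots:0)$. After a translation of the target, the formal projection is given by a finite tuple in $\mathfrak n^{d+1}$.

The degree $m$ homogenizations of the elements of $\bar V_m$ have base locus $\{y\}$. So for general $f\in V_m^{d+1}$, the only common zero of the homogenized $f_i$ on $Y$ is $y$. Then $(x_0^m:f_0:\dots:f_d)$ is a linear projection of the Veronese image. It is finite on $Y$, and $y$ is the only point of its fibre. By C$_m$-flatness, $f$ is good. Theorem 3.4 shows that every finite tuple is good, as required. ∎

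## 5. Proof of Theorem C

### The family

Put
$$\nu=3(m+1)(p-1),\quad \mu=(m+1)\nu,\quad q=\mu+m+1,\quad l=q(p-1)+1,$$
and let $A=k[\epsilon_1,\dots,\epsilon_l]/(\epsilon_1^2,\dots,\epsilon_l^2)$. Every $a\in\mathfrak m_A$ satisfies $a^p=0$.

Let $N=q+1+l$. Use affine coordinates $x_1,\dots,x_q,y,w_1,\dots,w_l$ on $\mathbb A^N\subset\mathbb P^N$, with origin $o$. For $c\in\mathbb F_p$ define
$$\phi_c(x)=(x,x^2,\dots,x^q,\ cx^q,\ \epsilon_1/x,\dots,\epsilon_l/x).$$
These maps extend to closed immersions $\mathbb P^1_A\setminus\{0\}\to\mathbb P^N_A\setminus\{o\}$ with disjoint images. Let $D$ be the scheme-theoretic closure of the union of the images.

The scheme $D$ is smooth over $A$ away from $o$. Its closed fibre is generically reduced and supported on $p$ smooth curves through $o$. Hence $e=p$. For $M=\hat{\mathcal O}_{D,o}$ we have $M[1/x_1]=\prod_{c\in\mathbb F_p}A((x))$.

Let $X$ be cut out by $N-2$ general forms of large degree in the ideal of $D$. Their reductions are general forms in the ideal of $D_k$. By Bertini's theorem, $X_k$ is a complete intersection surface that is smooth off $D_k$ and at the generic points of $D_k$. It is therefore normal, and $X$ is $A$-flat. Outside a finite set both $X$ and $D$ are smooth over $A$. So $D$ is a relative Mumford divisor on $X$.

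### $D$ is not K-flat

Take $t=x_1$ and $g=y^{p-1}w_1\cdots w_l$. The trace of $g$ over $A((x))$ is
$$\sum_{c\in\mathbb F_p}c^{p-1}\,\epsilon_1\cdots\epsilon_l\,x^{q(p-1)-l}=-\frac{\epsilon_1\cdots\epsilon_l}{x}\notin A[[x]].$$
By Lemma 3.1, $D$ is not formally K-flat at $o$. By Theorem A it is not K-flat.

### $D$ is C$_j$-flat for $j\le m$

By (D1), (D2) and (D4), only the completed stalk at $o$ matters. After a linear change of the target, a projection of degree at most $m$ is given near $o$ by $(s_1/s_0,s_2/s_0)$, with $s_0\in1+V_m$ and $s_1,s_2\in V_m$. By Lemma 3.3, applied to $V=s_0^{-1}V_m$, we may assume that the coefficient of $x_1$ in $s_1$ is a unit. Put $t=s_1/s_0$ and $g=s_2/s_0$. Then $t$ is a parameter, and we must show that $g\in\Sigma_t$.

The Laurent polynomials $\phi_0^*s_0-1$, $\phi_0^*s_1$ and $\phi_0^*s_2$ have poles of order at most $m$. Their coefficients of $x^{-m},\dots,x^0$ lie in $\mathfrak m_A$. Let $I$ be the ideal generated by these $3(m+1)$ coefficients. Then $I^{\nu+1}=0$. Hence
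$$\Lambda=A[[x]]\big[Ix^{-m-1}\big]\subset A((x))$$
is a complete local ring, finite over $A[[x]]$, and
$$x^\mu\Lambda\subset A[[x]].\tag{1}$$

We have $\phi_c^*s_i-\phi_0^*s_i\in x^{q-m}A[x]=x^{\mu+1}A[x]$. Also $\phi_c^*s_0\in1+x\Lambda$ and $\phi_c^*s_1\in x\Lambda^\times$. Therefore $\phi_c^*t=xu_c$ with $u_c\in\Lambda^\times$, and $g_c:=\phi_c^*g\in\Lambda$. Moreover
$$u_c\equiv u_0,\qquad g_c\equiv g_0\pmod{x^\mu\Lambda}.\tag{2}$$

The substitution $\sigma_c:x\mapsto xu_c$ is a continuous $A$-endomorphism of $\Lambda$. The maximal ideal of $\Lambda$ is generated by $\mathfrak m_A$, $x$ and $Ix^{-m-1}$, and $\sigma_c$ multiplies each of these generators by a unit. So $\sigma_c$ is surjective. It is therefore an automorphism of the Noetherian ring $\Lambda$, and hence of $\Lambda[1/x]=A((x))$.

By (2), all the $\sigma_c$ induce the same automorphism of $\Lambda/x^\mu\Lambda$. So the elements $b_c=\sigma_c^{-1}(g_c)\in\Lambda$ satisfy $b_c\equiv b_0\pmod{x^\mu\Lambda}$.

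Identify $P$ with $A[[x]]$. Then $Q=A((x))$ acts on the $c$-th factor of $M_Q$ through $\sigma_c$, and $g$ acts there as the scalar $b_c$. Thus
$$\chi_t(g)=\prod_{c\in\mathbb F_p}(T-b_c)\equiv(T-b_0)^p=T^p-b_0^p\pmod{x^\mu\Lambda[T]}.$$
Since $b_0\in k[[x]]+\mathfrak m_AA((x))$, we have $b_0^p\in k[[x]]$. Together with (1), this gives $\chi_t(g)\in A[[x]][T]$. ∎

## 6. The fundamental class

From now on $k$ is algebraically closed of characteristic 0, and $A$ is an Artinian local $k$-algebra with residue field $k$.

Let $W=\mathbb P^N_k$, and let $\Gamma\subset W$ be closed of pure dimension $d$ and codimension $c$. Write $\eta$ for the generic points of $\Gamma$ and $\zeta$ for its codimension one points. Put
$$\mathcal R^j=\mathcal H^c_\Gamma(\Omega^j_W),\qquad \mathcal M^j=\bigoplus_\eta i_{\eta*}H^c_\eta(\Omega^j_W).$$
The Cousin resolution of $\Omega^j_W$ [H, Ch. IV] gives an exact sequence
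$$0\to\mathcal R^j\to\mathcal M^j\xrightarrow{\ \partial\ }\bigoplus_\zeta i_{\zeta*}H^{c+1}_\zeta(\Omega^j_W),\tag{3}$$
compatible with the exterior derivative. Call a section of $\mathcal M^j\otimes_kA$ *regular* if it lies in $\mathcal R^j\otimes_kA$.

Let $Z\subset W_A$ be a closed subscheme with support $\Gamma$ that is cut out at each $\eta$ by $c$ equations $h_1,\dots,h_c$. It is then $A$-flat at each $\eta$. Relative Mumford divisors are of this kind. The Čech classes of
$$\frac{dh_1}{h_1}\wedge\dots\wedge\frac{dh_c}{h_c}$$
define a section $\operatorname{cl}(Z)\in H^0(\mathcal M^c)\otimes A$. By the transformation law for generalized fractions, it does not depend on the equations.

**Theorem D.** *$\mathcal O_Z$ is K-flat if and only if $\operatorname{cl}(Z)$ is regular.*

*Proof.* Work in an affine chart $\mathbb A^N$, and let $I\subset A[x]$ be the ideal of $Z$. Let $t:\mathbb A^N_A\to\mathbb A^d_A$ be a linear projection that is finite on $Z\cap\mathbb A^N_A$. Put $P^\circ=A[t]$, with total ring of fractions $Q^\circ$. Let $\operatorname{Tr}_t:A[x]\to Q^\circ$ be the trace on the free $Q^\circ$-module $(A[x]/I)\otimes Q^\circ$.

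We use two standard facts about residues [H, III.8–9], [C, App. A]. First, the relative residue gives an isomorphism
$$H^c_\Gamma\big(\mathbb A^N_A,\Omega^c_{\mathbb A^N_A/\mathbb A^d_A}\big)\cong\varinjlim_s\operatorname{Hom}_{P^\circ}(A[x]/I^s,P^\circ),$$
compatible with localization to $Q^\circ$. Second, by the trace formula (R6), the image of $\operatorname{cl}(Z)$ corresponds over $Q^\circ$ to $\pm\operatorname{Tr}_t$. Therefore
$$\text{the image of }\operatorname{cl}(Z)\text{ in relative forms is regular}\iff\operatorname{Tr}_t(A[x])\subset P^\circ.\tag{4}$$

After completing $P^\circ$ at a closed point, $A[x]/I$ splits into the rings $\hat{\mathcal O}_{Z,y}$ over that point, and $\operatorname{Tr}_t$ becomes the sum of their traces. So the right side of (4) says that all these local traces take values in the completion of $P^\circ$. By Newton's identities, this means that $\Sigma_t=R$ at every closed point $y$ of the chart, once $t$ is translated to vanish at $y$.

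Suppose $\operatorname{cl}(Z)$ is regular. By (4) and Lemma 3.1, general linear tuples are good at every $y$. Theorem 3.4 gives formal K-flatness, hence K-flatness.

Conversely, suppose $\mathcal O_Z$ is K-flat. By Theorem A and Lemma 3.1, both sides of (4) hold for every $t$. Choose general linear coordinates, so that all $\binom Nd$ coordinate projections are finite on $\Gamma\cap\mathbb A^N$. Then $\Omega^c_{\mathbb A^N}$ maps isomorphically onto the direct sum of the corresponding sheaves of relative $c$-forms. Hence $\operatorname{cl}(Z)$ is regular on each chart. ∎

## 7. Tangent space and obstructions

Let $X\subset W$ be a closed $S_2$ subscheme of pure dimension $n=d+1$. Let $D\subset X$ be a Mumford divisor with support $\Gamma$. Define the flasque sheaf
$$\mathcal N=\bigoplus_\eta i_{\eta*}\big(\mathcal O_X(D)/\mathcal O_X\big)_\eta.$$
At $\eta$, choose equations $h_2,\dots,h_c$ of $X$ in $W$, and an equation $h_1$ of $D$ in $X$. For $v\in\mathcal N_\eta$, lifted to $h_1^{-1}\mathcal O_{W,\eta}$, put
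$$\gamma(v)=\Big[v\,\frac{dh_2}{h_2}\wedge\dots\wedge\frac{dh_c}{h_c}\Big]\in H^c_\eta(\Omega_W^{c-1}).$$
This is independent of the choices, again by the transformation law. Define
$$\theta=d\circ\gamma:\mathcal N\to\mathcal M^c/\mathcal R^c,\qquad\mathcal T=\ker\theta,\qquad\operatorname{Ob}=\operatorname{coker}H^0(\theta).$$
Since $\mathcal N$ is flasque, there is an exact sequence
$$0\to H^1(\mathcal T)\to\operatorname{Ob}\to H^0(\operatorname{coker}\theta),$$
which separates global from local obstructions. We do not claim that $\operatorname{Ob}$ is finite-dimensional.

**Theorem E.**

1. *Let $A'\to A$ be a surjection of Artinian local $k$-algebras with kernel $J$, where $\mathfrak m_{A'}J=0$. Let $X_{A'}\subset W_{A'}$ be a flat deformation of $X$, and let $D_A\subset X_A$ be a K-flat deformation of $D$. There is a functorial class in $\operatorname{Ob}\otimes J$ that vanishes if and only if $D_A$ has a K-flat lift to $X_{A'}$. The K-flat lifts, if they exist, form a torsor under $H^0(\mathcal T)\otimes J$. In particular $T_{[D]}\operatorname{KDiv}(X)=H^0(\mathcal T)$.*
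2. *There is a natural inclusion $\mathcal Hom_X(\Omega^n_X,\omega_D)\subset\mathcal T$.*
3. *Equality holds if $k=\mathbb C$ and, along $D$, the scheme $X$ has quotient singularities outside a subset of codimension at least 3 in $X$.*

Every klt variety satisfies the hypothesis of (3), by [GKKP, Prop. 9.3].

*Proof.* (1) A relative Mumford divisor over an Artinian base is determined by its principal ideals at the points $\eta$, and these can be lifted arbitrarily. So the lifts $D'$ of $D_A$ as a relative Mumford divisor form a nonempty torsor under $H^0(\mathcal N)\otimes J$. The element $v\otimes j$ replaces an equation $h_1$ by $h_1(1+jv)$. Since $d\log(1+jv)=j\,dv$,
$$\operatorname{cl}(D'+v\otimes j)=\operatorname{cl}(D')+d\gamma(v)\otimes j.\tag{5}$$

By Theorem D for $D_A$, the class of $\operatorname{cl}(D')$ modulo regular sections lies in $H^0(\mathcal M^c/\mathcal R^c)\otimes J$. Define the obstruction to be its image in $\operatorname{Ob}\otimes J$. By (5) it does not depend on $D'$. It is functorial because $\operatorname{cl}$ commutes with base change. The remaining assertions follow from (5) and Theorem D for $D'$.

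(2) Since $n+c-1=N$, the subsheaf of $\mathcal R^{c-1}$ killed by the ideal of $D$ is
$$\mathcal Ext^c_W(\mathcal O_D,\Omega_W^{c-1})=\mathcal Hom(\Omega^n_W,\omega_D).$$
At $\eta$, the map $\gamma$ is, up to sign, the adjunction isomorphism $\mathcal N_\eta\cong\mathcal Hom(\Omega^n_X,\omega_D)_\eta$ followed by the inclusion into this sheaf.

The sheaf $\omega_D$ has no embedded points. So a map $\Omega^n_W\to\omega_D$ factors through $\Omega^n_X$ as soon as it does so generically. Therefore
$$\gamma^{-1}(\mathcal R^{c-1})=\mathcal Hom_X(\Omega^n_X,\omega_D).$$
If $\gamma(v)$ is regular, so is $d\gamma(v)$. This gives the inclusion.

(3) Suppose $d\gamma(v)$ is regular. By the sequence (3), we must show that
$$\beta=\partial_\zeta\gamma(v)\in H^{c+1}_\zeta(\Omega_W^{c-1})$$
vanishes for each $\zeta$. We know that $d\beta=0$.

At a general closed point $x$ of $\overline{\{\zeta\}}$, the germ of $X$ is $(\mathbb C^2/G)\times\mathbb C^{n-2}$ for a finite, possibly trivial, group $G\subset\mathrm{GL}_2$. The ring of $G$-invariants is positively graded. We can therefore write
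$$\hat{\mathcal O}_{W,x}=k[[y_1,\dots,y_{c+1},u_1,\dots,u_{n-2}]],$$
where $\overline{\{\zeta\}}$ is given by $y=0$, and $X$ is given by polynomials in $y$ that are homogeneous for some weights $w_i>0$.

Pass to the localization of this ring at the prime $(y)$. It is faithfully flat over $\mathcal O_{W,\zeta}$, so it suffices to prove $\beta=0$ there.

The vector field $\xi=\sum w_iy_i\,\partial/\partial y_i$ preserves the ideal of $X$. Hence $\iota_\xi(dh_2\wedge\dots\wedge dh_c)$ has coefficients in $(h_2,\dots,h_c)$, and so $\iota_\xi\gamma(v)=0$. It follows that $\iota_\xi\beta=0$. Cartan's formula now gives
$$L_\xi\beta=d\iota_\xi\beta+\iota_\xi d\beta=0.$$

Over $\operatorname{Frac}k[[u]]$, the local cohomology module containing $\beta$ has the basis
$$y_1^{-a_1}\cdots y_{c+1}^{-a_{c+1}}\,dy_K\wedge du_{K'},\qquad a_i\ge1,\quad |K|+|K'|=c-1.$$
The operator $L_\xi$ is linear over this field and diagonal in this basis. Its eigenvalues are $\sum_{i\in K}w_i-\sum_ia_iw_i$. They are negative, because $K$ omits at least two indices. Hence $\beta=0$. ∎
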